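\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}{Question}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\sph}{\mathbb S^2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\re}{\operatorname{Re}}

\title[Perimeters of central sections]{Perimeters of central sections do not
determine an origin-symmetric convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gardner asked whether an origin-symmetric convex body in $\R^3$ is determined
by the perimeters of its central plane sections. We give a negative answer. We
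construct two origin-symmetric convex bodies, with real-analytic boundaries of
positive curvature, whose central sections have equal perimeters and whose
volumes are different. In particular, the volume difference inequality for
areas of sections has no analogue for perimeters.

\smallskip
\noindent\textbf{2020 Mathematics Subject Classification:} 52A15, 52A38, 44A12.

\smallskip
\noindent\textbf{Keywords:} Central sections, perimeter, volume difference,
weighted Funk transform.
\end{abstract}

\maketitle

\section{Introduction}

Let $K,L\subset\R^3$ be origin-symmetric convex bodies. Each unit vector
$u\in\sph$ gives a central section $K\cap u^\perp$. We write $|K|$ for the
volume of $K$, $|K\cap u^\perp|$ for the area of the section, and $P_K(u)$ for
its perimeter.

By Funk's theorem, the areas of the central sections determine $K$
\cite[Chapter~7]{GardnerBook}. They also control its volume. Koldobsky's
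stability theorem~\cite{Koldobsky}, together with Gardner's solution of the
Busemann--Petty problem in $\R^3$~\cite{Gardner94}, gives
\begin{equation}\label{eq:area}
\bigl||K|^{2/3}-|L|^{2/3}\bigr|
\le\max_{u\in\sph}\bigl||K\cap u^\perp|-|L\cap u^\perp|\bigr|.
\end{equation}
Giannopoulos and Koldobsky~\cite{GK} studied such volume difference
inequalities for nested bodies in $\R^n$ and sections of codimension $k$.
Tao~\cite{Tao} recently proved that their constant is at least of order
$\sqrt{n/k}$.

These results rest on the fact that the volume of a section is a linear
transform of a power of the radial function. The perimeter has no such
representation, and for it even the question of uniqueness has, to our
knowledge, remained open. It is Problem~7.6 in Gardner's
book~\cite{GardnerBook}.

\begin{question}\label{q}
Let $K,L\subset\R^3$ be origin-symmetric convex bodies such that
$P_K(u)=P_L(u)$ for every $u\in\sph$. Is $K=L$?
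\end{question}

The known results for symmetric bodies are affirmative. Howard, Nazarov,
Ryabogin and Zvavitch~\cite{HNRZ} proved uniqueness among $C^1$ star bodies of
revolution. Rusu~\cite{Rusu} proved it for analytic one-parameter deformations
of the ball, and Yaskin~\cite{Yaskin} proved it for polytopes. The
counterexamples of Ryabogin and Yaskin~\cite{RY} concern bodies that are not
origin-symmetric.

We show that the answer to Question~\ref{q} is negative, and that the
perimeters do not even determine the volume.

\begin{theorem}\label{thm:main}
There are $\delta,t\in(0,1)$ with the following property. Let $L$ be the body
of revolution
\[
L=\Bigl\{x:\Bigl(1-\frac t{24}\Bigr)\sqrt{x_1^2+x_2^2+\delta x_3^2}
+\frac t{24}\sqrt{x_1^2+x_2^2+25\delta x_3^2}\le1\Bigr\}.
\]
Then there is an origin-symmetric convex body $K\subset\R^3$, with
real-analytic boundary of positive Gauss curvature, such that
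\[
P_K(u)=P_L(u)\quad\text{for every }u\in\sph,\qquad\text{and}\qquad |K|<|L|.
\]
\end{theorem}

Thus $K$ and $L$ are not congruent, and no inequality like \eqref{eq:area}
holds for perimeters, whatever the constant or the exponents. The body $K$ that
we construct is not invariant under all rotations about the axis of $L$.
Rotating it therefore gives a continuum of different bodies with the same
perimeter function. Our bodies are long and thin, and we do not decide whether
a constant perimeter function characterizes the ball.

The derivative of $K\mapsto P_K$ at $L$ is a Funk transform with a positive
weight. Boman~\cite{Boman} showed that a Radon transform with a positive weight
can have a kernel. Here the weight is dictated by the body, and we produce a
kernel as follows. As in Cormack's work~\cite{Cormack}, circular harmonics
reduce the transform to Volterra operators in one variable. For the harmonic of
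order four and $\delta\to0$, this operator tends to multiplication by a
function with two double zeros. One zero corresponds to the waist of $L$ and
the other to its tips. Invertibility is then decided by an explicit $2\times2$
determinant, which changes sign as $t$ goes from $0$ to $1$. The degree
argument of Krasnosel'skii~\cite{Kras} turns this change of sign into exact
solutions of $P_K=P_L$. A second-order expansion compares the volumes.

Section~\ref{sec:prelim} contains the facts that we need about weighted Funk
transforms, the perimeter map and Laplace transforms. In
Section~\ref{sec:proof} we compute the determinant in
Proposition~\ref{prop:det}, prove the estimate for the volume in
Lemma~\ref{lem:volume}, and deduce Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

Let $H^r$ be the Sobolev space of order $r$ of even functions on $\sph$, and
fix $M=40$. For $u\in\sph$, let $e=e(\tau)$ parametrize $\sph\cap u^\perp$ by
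arc length. A dot denotes $d/d\tau$. For a function $W$ on the pairs of
orthogonal unit vectors, put
\[
R_W\phi(u)=\int_0^{2\pi}W(e,u)\,\phi(e)\,d\tau .
\]
The Funk transform $R_1$ annihilates odd functions. Its eigenvalue on the
spherical harmonics of even degree $j$ has size comparable to $(1+j)^{-1/2}$,
so $R_1:H^r\to H^{r+1/2}$ is an isomorphism. Extend $W$ to a periodic function
on $\R^3\times\R^3$ and expand it in a Fourier series. This writes $R_W$ as a
sum of operators $\phi\mapsto f_1R_1(f_2\phi)$. Hence $R_W$ gains half a
derivative when $W$ is smooth, and for all $\phi$, even or not,
\begin{equation}\label{eq:half}
\|R_W\phi\|_{H^{1/2}}\le C\|W\|_{C^{10}}\|\phi\|_{L^2}.
\end{equation}

If $W$ is smooth, positive and even in each variable, then $R_W^*R_W$ and
$R_WR_W^*$ are elliptic pseudodifferential operators of order $-1$ on the
projective plane~\cite{Quinto}. Therefore $R_W:H^r\to H^{r+1/2}$ is Fredholm,
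and even solutions of $R_W\phi=f$ or $R_W^*\phi=f$ are smooth when $f$ is
smooth. The homotopy $1-\sigma+\sigma W$, $0\le\sigma\le1$, shows that the
index is zero.

Let $q$ be a positive definite quadratic form on $\R^3$. If lengths are
measured by $q$, the perimeter function of the body with radial function $\rho$
is
\[
P_q(\rho)(u)=\int_0^{2\pi}q(\dot\rho\,e+\rho\,\dot e)^{1/2}\,d\tau .
\]

\begin{lemma}\label{lem:analytic}
The map $(q,\rho)\mapsto P_q(\rho)$, defined for positive $\rho\in H^M$, is
real-analytic with values in $H^{M+1/2}$. If $P_q(\rho)$ is a real-analytic
function on $\sph$ and $DP_q(\rho)$ is Fredholm, then $\rho$ is real-analytic.
\end{lemma}

\begin{proof}
The formula makes sense for complex $(q,\rho)$ near a real pair, and it is
holomorphic in $(q,\rho)$ for each $u$. For the first assertion it is therefore
enough to prove local boundedness in $H^{M+1/2}$. By approximation we may take
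$\rho$ smooth.

Apply at most $M$ infinitesimal rotations to $P_q(\rho)$. We obtain integrals
of smooth functions of $(e,\dot e,\rho,\dot\rho)$ multiplied by factors
$\Omega^\alpha\rho$ or $(\Omega^\alpha\rho)^{\textstyle\cdot}$. Here
$\Omega^\alpha$ is a product of $|\alpha|$ rotation fields, and the orders
$|\alpha|$ add up to at most $M$. In each integral select a factor with the
largest $|\alpha|$, and integrate by parts if it carries a dot. The result is
$R_W(\Omega^\alpha\rho)$, where $W$ involves at most $M/2+2$ derivatives of
$\rho$. Since $H^M\subset C^{M/2+12}$, the bound follows from \eqref{eq:half}.

For the second assertion, choose a vector $\lambda$ of finitely many
functionals, given by integration against polynomials, that is injective on
$\ker DP_q(\rho)$. The analytic map
$(q',\rho')\mapsto(q',P_{q'}(\rho'),\lambda\rho')$ has at $(q,\rho)$ an
injective derivative with closed range of finite codimension. So it has an
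analytic local left inverse. For a rotation $U$ near the identity, it sends
$(q\circ U,\rho\circ U)$ to $(q\circ U,P_q(\rho)\circ U,\lambda(\rho\circ U))$,
which is analytic in $U$. Hence $U\mapsto\rho\circ U\in H^M$ is analytic, and
so is $\rho$.
\end{proof}

Let $\rho=1/g$ be smooth, with $g+\ddot g>0$ on every great circle. Put
$\Gamma=e/g$, and let $[\cdot,\cdot]$ be the area form of $q$ in $u^\perp$. The
first and second variations of the length of the curve $(1+\phi)\Gamma$ are
\[
\int\frac{[\Gamma,\dot\Gamma][\dot\Gamma,\ddot\Gamma]}{q(\dot\Gamma)^{3/2}}
\,\phi\,d\tau
\qquad\text{and}\qquad
\int\frac{[\Gamma,\dot\Gamma]^2}{q(\dot\Gamma)^{3/2}}\,\dot\phi^2\,d\tau .
\]
Since $[\Gamma,\dot\Gamma]=[e,\dot e]/g^2$ and
$[\dot\Gamma,\ddot\Gamma]=[e,\dot e](g+\ddot g)/g^3$, we obtain
\begin{equation}\label{eq:taylor}
P_q(\rho(1+\phi))=P_q(\rho)+R_W\phi
+\frac12\int_0^{2\pi}W\frac{g}{g+\ddot g}\,\dot\phi^2\,d\tau
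+O(\|\phi\|_{H^M}^3),
\end{equation}
where
\begin{equation}\label{eq:W}
W=\frac{[e,\dot e]^2\,g\,(g+\ddot g)}{q(g\dot e-\dot g e)^{3/2}} .
\end{equation}

We use the standard reduction of a Fredholm operator to a matrix; see
\cite{SZ}. Let $T:\cX\to\cY$ have index zero. A \emph{bordering} of $T$ is a
pair of bounded linear maps $\mu:\cX\to\R^d$ and $\iota:\R^d\to\cY$ such that
$(\phi,c)\mapsto(T\phi-\iota c,\mu\phi)$ is injective, and hence invertible.
Its \emph{effective matrix} $E$ is defined by the rule that $T\phi=\iota c$
implies $c=E\mu\phi$. The operator $T$ is invertible if and only if
$\det E\ne0$. A bordering always exists, and it also serves for all operators
near $T$. In particular, an analytic family of such operators on an interval
is invertible off a discrete set if it is invertible at one point.

We also use uniqueness for Abel's equation~\cite{GV}. Suppose that $a$ is
smooth, $a(X,X)\ne0$, and $v$ is integrable. If
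$\int_{X_0}^S(S-X)^{-1/2}a(S,X)v(X)\,dX=0$ for $X_0<S<X_1$, then $v=0$ on
$(X_0,X_1)$.

For $\ell>0$ and an integer $r$, let $\cH^r$ be the space of distributions $v$
on $(-\infty,\ell)$, supported in $[0,\ell)$, with
\[
\|v\|_r:=\|\partial^rv\|_{L^2(-\infty,\ell)}<\infty .
\]
Here $\partial^{-1}$ is convolution with the Heaviside function. These spaces
are preserved by smooth multipliers and by smooth increasing changes of
variable. Let $\beta(z)$ be holomorphic, with $|\beta(z)|\le C_0|z|^{-l}$ for
$\re z\ge1$. By the Paley--Wiener and Plancherel theorems, the convolution with
Laplace transform $\beta$ satisfies
\begin{equation}\label{eq:PW}
\|\beta\|_{\cH^r\to\cH^{r+l}}\le e^\ell C_0\qquad\text{for every }r.
\end{equation}

\begin{lemma}\label{lem:laplace}
For integers $l,j\ge0$ and $\re z>0$, let
\[
\Phi_{lj}(z)=\int_0^\infty e^{-zy}y^{l-1/2}(1+y)^{-3/2-j}\,dy .
\]
With positive constants independent of $j$,
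\begin{gather*}
|\Phi_{00}(z)|\ge c(1+|z|)^{-1/2},\qquad |\Phi_{0j}(z)|\le C(1+|z|)^{-1/2},\\
|\Phi_{lj}(z)|\le C_l|z|^{-l}\min\{|z|,|z|^{-1}\}^{1/2}\qquad(l\ge1).
\end{gather*}
\end{lemma}

\begin{proof}
Rotate the path of integration to $y=re^{-i\vartheta}$, where
$\vartheta=\arg z$. Then $e^{-zy}=e^{-|z|r}$ and $|1+y|\ge\max\{1,r\}$. For
$|z|\ge1$, the upper bounds follow from $|1+y|\ge1$. For $|z|\le1$, use
integrability when $l=0$, and $|1+y|^{-3/2-j}\le1/r$ when $l\ge1$. The argument
of $(1+y)^{-3/2}$ lies between $0$ and $3\vartheta/2$, hence within $3\pi/8$ of
$3\vartheta/4$. Thus $|\Phi_{00}(z)|\ge\cos(3\pi/8)\,\Phi_{00}(|z|)$, which
gives the lower bound.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It is convenient to put the parameter $\delta$ into the metric. For
$0\le t\le1$ and $0<\delta\le1$, let
\[
q_\delta(x)=\delta(x_1^2+x_2^2)+x_3^2,\qquad
g(X)=1-\frac t{24}+\frac t{24}\sqrt{1+24X},\qquad
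\rho_t(x)=\frac1{g(x_3^2)} .
\]
The body with radial function $\rho_t$ has positive curvature, since its norm
is a convex combination of two Euclidean norms. The map
$\operatorname{diag}(1,1,\delta^{-1/2})$ takes it to the body $L$ of
Theorem~\ref{thm:main}, and it takes $q_\delta$-lengths to a fixed multiple of
Euclidean lengths. So we look for nonzero solutions of
\[
\mathcal F(t,\phi):=P_{q_\delta}(\rho_t(1+\phi))-P_{q_\delta}(\rho_t)=0 .
\]
Let $T_t=D_\phi\mathcal F(t,0)=R_W$. From now on, constants do not depend on
$t$ or on small $\delta$.

Up to symmetry, every great circle is
\[
e=(\sqrt{1-S}\cos\tau,\ \sin\tau,\ \sqrt S\cos\tau),\qquad 0\le S\le1,
\]
with normal $u_S=(-\sqrt S,0,\sqrt{1-S})$. Put $X=e_3^2$ and
$Y=S-X=\dot e_3^2$. Then $\dot X^2=4XY$ and $\ddot X=2(Y-X)$. Define
\begin{gather*}
A=g-2Xg'=1-\frac t{24}+\frac{t}{24\sqrt{1+24X}},\qquad
B=2g'+4Xg''=\frac{t}{(1+24X)^{3/2}},\\
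\gamma=(1-\delta)A^2+4\delta Xg'^2 .
\end{gather*}
The three ingredients of \eqref{eq:W} are
\[
g+\ddot g=A+YB,\qquad [e,\dot e]^2=\delta\bigl(S+\delta(1-S)\bigr),\qquad
q_\delta(g\dot e-\dot ge)=\gamma Y+\delta g^2 .
\]
So $W$ is smooth and positive. For small $\delta$, put $b=g^2/\gamma$,
$\kappa=B/A$ and $h=gA\gamma^{-3/2}$. These are functions of $X$, bounded in
$C^\infty[0,1]$, and $b,h$ are bounded away from zero. Let
\[
\cK(S,X)=\frac{\delta\,(1+\kappa Y)}{Y^{1/2}(Y+\delta b)^{3/2}} .
\]

Let $\varphi$ be the azimuthal angle. For even $k\ge0$, let $\cX_k\subset H^M$
and $\cY_k\subset H^{M+1/2}$ consist of the functions $f(x_3^2)\cos k\varphi$.
By symmetry $T_t$ maps $\cX_k$ to $\cY_k$. The homotopy in
Section~\ref{sec:prelim} has the same symmetry, so this restriction has index
zero. Write $v=hX^{-1/2}\psi$. Since $|d\tau|=dX/(2\sqrt{XY})$, the function
$\phi=\psi(x_3^2)\in\cX_0$ satisfies
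\begin{equation}\label{eq:mode0}
T_t\phi(u_S)=2\bigl(S+\delta(1-S)\bigr)\int_0^S\cK(S,X)v(X)\,dX .
\end{equation}
By uniqueness for Abel's equation, $T_t:\cX_0\to\cY_0$ is invertible. For
$\phi=\psi(x_3^2)\re(x_1+ix_2)^4\in\cX_4$ we get
\begin{equation}\label{eq:mode4}
T_t\phi(u_S)=2\,\frac{S+\delta(1-S)}{S^2}\,\cT v(S),\qquad
\cT v(S)=\int_0^Sp(S,X)\,\cK(S,X)\,v(X)\,dX,
\end{equation}
where
\[
p(S,X)=(1-S)^2X^2-6(1-S)XY+Y^2 .
\]
Note that $p(S,X)=p(1-X,1-S)$. For this reason the next lemma applies both to
$\cT$ near $0$ and to its adjoint near $1$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1/8]$ and to $0$ on
$[1/4,\infty)$. The \emph{moments} of a distribution $v$ supported in $X\ge0$
are $\langle v,\chi\rangle$ and $\langle v,X\chi\rangle$. For
$m=(m_0,m_1)\in\R^2$, let $v^m$ be the distribution
$f\mapsto m_0f(0)+m_1f'(0)$.

\begin{lemma}\label{lem:concentration}
Let $a(S,X)$ and $b(S,X)$ range over a bounded set of smooth functions on
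$0\le X\le S\le3/4$, bounded below by a positive constant. There is an integer
$s\ge3$ such that the following holds for all small $\delta$, with $\ell=3/4$.
For every $m\in\R^2$ there is exactly one $v\in\cH^{-s}$ with
$X^2v\in\cH^{2-s}$ and moments $m$ that satisfies, as a distribution,
\[
\int_0^S\frac{\delta\,p(S,X)\,a(S,X)}{Y^{1/2}(Y+\delta b(S,X))^{3/2}}
\,v(X)\,dX=0,\qquad S<3/4 .
\]
Moreover,
\begin{equation}\label{eq:concentration}
\|v-v^m\|_{-s}+\|X^{s+1}v\|_0\le C\delta^{1/2}|m| .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We bring the kernel to a normal form.

Put $\Theta(X)=\int_0^Xd\xi/b(\xi,\xi)$, $x=\Theta(X)$ and
$y=\Theta(S)-\Theta(X)$. The interval now has the bounded length
$\ell=\Theta(3/4)$. We have $Y=y\eta$ with $\eta$ smooth and positive, and
$b/\eta=1+yb_1$ with $b_1$ smooth. Hence
\[
Y+\delta b=\eta\,(1+\delta b_1)(y+\delta\tilde b),\qquad
\tilde b=(1+\delta b_1)^{-1}=1+O(\delta)\ \text{ in }C^\infty .
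\]
On $y=0$ the function $p$ is $x^2$ times a positive smooth function. Its
quadratic part at the origin is a positive multiple of $x^2-6xy+y^2$. After we
absorb a positive smooth function of $x$ into $v$, the kernel becomes
\begin{equation}\label{eq:normal}
\frac{\delta\,(x^2-6xy+y^2+a_1x^2y+a_2xy^2+a_3y^3)}
{y^{1/2}(y+\delta\tilde b)^{3/2}},
\end{equation}
with $a_1,a_2,a_3$ bounded in $C^\infty$. These changes preserve the spaces in
the statement and the plane $\{v^m:m\in\R^2\}$.

\textbf{Step 2.} We estimate the operators that make up \eqref{eq:normal}.

Let $\Lambda$ be the convolution with Laplace transform $1/\Phi_{00}(\delta z)$.
It is injective. For smooth $a(x,y)$, let $V_l[a]$ be the operator with kernel
$\delta\,a\,y^{l-1/2}(y+\delta\tilde b)^{-3/2}$, followed by $\Lambda$. Put
$\beta_l(z)=\delta^l\Phi_{l0}(\delta z)/\Phi_{00}(\delta z)$, so that
$\beta_0=1$. We claim that for fixed $r$ and $l$, for $a$ in a bounded set of
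$C^\infty$, and for small $\delta$,
\begin{gather}
\|V_l[1]-\beta_l\|_{\cH^r\to\cH^{r+l}}\le C\delta,\qquad
\|V_l[a]\|_{\cH^r\to\cH^{r+l}}\le C,\label{eq:V1}\\
\|V_l[a]\|_{\cH^r\to\cH^{r+l-1}}\le C\delta^{1/2}\qquad(l\ge1).\label{eq:V2}
\end{gather}
To see this, expand
\[
(y+\delta\tilde b)^{-3/2}
=\sum_{j\ge0}\binom{-3/2}{j}(\tilde b-1)^j\,\delta^j(y+\delta)^{-3/2-j}.
\]
For each $N$ and $j\ge1$, the $C^N$ norm of $(\tilde b-1)^j$ is at most
$(C_N\delta)^j$. Extend $a(\tilde b-1)^j$ periodically in $y$ and expand it in a
Fourier series. A term $f(x)e^{i\lambda y}$ contributes multiplication by $f$,
followed by the convolution with Laplace transform
\[
\delta^l\,\Phi_{lj}\bigl(\delta(z-i\lambda)\bigr)/\Phi_{00}(\delta z).
\]
For $\re z\ge1$, the numbers $|z-i\lambda|$ and $|z|$ differ by a factor of at
most $1+|\lambda|$. By Lemma~\ref{lem:laplace}, this transform is bounded by
$C_l(1+|\lambda|)^{l+1/2}|z|^{-l}$. When $l\ge1$ there is an additional factor
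$\min\{1,|\delta z|^{1/2}\}$. Applying \eqref{eq:PW} and summing over $\lambda$
and $j$ proves the claim. The same bound shows that
\begin{equation}\label{eq:beta}
\|\beta_l\|_{\cH^r\to\cH^{r+l}}\le C_*\qquad(l=1,2),
\end{equation}
where $C_*$ does not depend on $r$.

\textbf{Step 3.} We divide by $x^2$ and solve the equation.

For $r\ge1$ we have $x\,\partial^rU=\partial^{r-1}(xU'-(r-1)U)$. Given
$F\in L^2(0,\ell)$, the function
\[
U(x)=-\int_1^{\ell/x}F(\xi x)\,\xi^{-r}\,d\xi,\qquad 0<x<\ell,
\]
extended by zero, solves $xU'-(r-1)U=F$. By Minkowski's inequality,
$\|U\|_0\le\|F\|_0/(r-1/2)$. Thus multiplication by $x$ has a right inverse
$D_r:\cH^{1-r}\to\cH^{-r}$ of norm at most $1/(r-1/2)$.

Every $v$ with $f=x^2v\in\cH^{2-s}$ is uniquely of the form
\[
v=v_0+D_sD_{s-1}f,\qquad v_0\in\{v^m:m\in\R^2\},
\]
and then $xv=xv_0+D_{s-1}f$. By \eqref{eq:normal}, our equation reads
\[
V_0[1](x^2v)-6V_1[1](xv)+V_2[1]v+V_1[a_1](x^2v)+V_2[a_2](xv)+V_3[a_3]v=0 .
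\]
Since $s\ge3$, we have $v_0\in\cH^{1-s}$ and $xv_0\in\cH^{2-s}$. By
\eqref{eq:V1} and \eqref{eq:V2}, the equation therefore takes the form
\[
\bigl(I-6\beta_1D_{s-1}+\beta_2D_sD_{s-1}+O(\delta^{1/2})\bigr)f
=O(\delta^{1/2})\,v_0\qquad\text{in }\cH^{2-s}.
\]
Use \eqref{eq:beta} to fix $s$ so large that the two middle operators have
total norm at most $1/2$. For small $\delta$ there is then a unique solution
$f$ for each $v_0$. It satisfies $\|f\|_{2-s}\le C\delta^{1/2}|v_0|$, where
$|v_0|$ is the length of the vector of moments of $v_0$. In particular,
$\|v-v_0\|_{-s}\le C\delta^{1/2}|v_0|$. So the solutions may be parametrized by
their own moments, and the first bound in \eqref{eq:concentration} follows.

\textbf{Step 4.} We prove the bound away from the origin.

For $N\ge2$, multiply the original equation by the power $(x+y)^{N-2}$ of its
output variable. This gives
\[
V_0[1](x^Nv)=-\sum_{l=1}^NV_l[a_{N,l}](x^{N-l}v),
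\]
with coefficients bounded in $C^\infty$. By \eqref{eq:V1}, the operator
$V_0[1]$ is boundedly invertible on each of the finitely many spaces $\cH^r$
that we use. Step~3 gives $\|x^Nv\|_{N-s}\le C|m|$ for $N=0,1$, and induction
extends this to $N\le s$. For $N=s+1$, we use \eqref{eq:V2} and obtain
$\|x^{s+1}v\|_0\le C\delta^{1/2}|m|$.
\end{proof}

We now border $T_t:\cX_4\to\cY_4$. Let $\mu_t\phi$ be the vector of moments of
the function $v$ in \eqref{eq:mode4}. For $c=(c_0,c_1)$, let $\iota c\in\cY_4$
be the smooth function for which $T_t\phi=\iota c$ means
\begin{equation}\label{eq:bordered}
\cT v(S)=\delta\,\chi(1-S)\bigl(c_0+c_1(1-S)\bigr).
\end{equation}

\begin{proposition}\label{prop:det}
For all small $\delta$ and all $t\in[0,1]$, the pair $(\mu_t,\iota)$ is a
bordering of $T_t:\cX_4\to\cY_4$. Its effective matrix satisfies
\[
\det E_t=-\tfrac{15}2t^2+24t-6+O(\delta^{1/2}).
\]
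In particular, $\det E_0<0<\det E_1$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We express $c$ as a pairing of two concentrated solutions.

Suppose that $T_t\phi=\iota c$, and let $m=\mu_t\phi$. By ellipticity $\phi$ is
smooth, so $\psi\in C^\infty[0,1]$. The right side of \eqref{eq:bordered}
vanishes for $S<3/4$. Hence on $[0,3/4)$ the function $v$ is the solution in
Lemma~\ref{lem:concentration} with moments $m$.

Let $n=(n_0,n_1)\in\R^2$. Apply the same lemma to the adjoint of $\cT$, in the
variable $Z=1-S$. We obtain a distribution $w$ on $(1/4,1]$ with moments $n$ in
this variable. It satisfies \eqref{eq:concentration} in this variable, and
$\langle w,\cT f\rangle=0$ for every $f\in C^\infty[0,1]$ supported in
$(1/4,1]$.

Choose a smooth $\chi_1$ equal to $1$ on $[0,3/8]$ and to $0$ on $[5/8,1]$.
Then $\langle w,\cT((1-\chi_1)v)\rangle=0$ and $\chi_1\cT v=0$. Pairing
\eqref{eq:bordered} with $w$ gives
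\begin{equation}\label{eq:pairing}
\delta(c_0n_0+c_1n_1)=\langle w,\cT(\chi_1v)-\chi_1\cT v\rangle .
\end{equation}
The operator on the right has the kernel
\[
\mathcal M(S,X)=p(S,X)\,\cK(S,X)\bigl(\chi_1(X)-\chi_1(S)\bigr),\qquad X<S,
\]
which is supported in $X\le5/8$, $S\ge3/8$.

\textbf{Step 2.} We find the leading term of this pairing.

Write $\mathcal M=\mathcal M_1+\mathcal M_2$, where
$\mathcal M_1=(1-\chi(X))(1-\chi(1-S))\mathcal M$. The kernel $\mathcal M_1$ is
supported in $1/8\le X\le S\le7/8$, and
\[
|\mathcal M_1|\le C\delta\,Y^{1/2}(Y+\delta)^{-3/2}\le C\delta^{1/2}Y^{-1/2}.
\]
So it has norm $O(\delta^{1/2})$ on $L^2$. By the $L^2$ bounds in
\eqref{eq:concentration}, it contributes $O(\delta^{3/2})|m||n|$ to
\eqref{eq:pairing}.

On the support of $\mathcal M_2$ we have $Y\ge1/8$. Hence $\mathcal M_2/\delta$
is bounded in $C^\infty$. Near $X=Z=0$ it equals, up to $O(\delta)$ in
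$C^\infty$,
\[
G(Z,X)=\Bigl(1-\frac{6ZX}{Y}+\frac{Z^2X^2}{Y^2}\Bigr)\bigl(1+\kappa(X)Y\bigr),
\qquad Y=1-X-Z .
\]
The first bound in \eqref{eq:concentration}, for $v$ and for $w$, now gives
\[
c_0n_0+c_1n_1=\sum_{i,j=0}^1n_jm_i\,\partial_Z^j\partial_X^iG(0,0)
+O(\delta^{1/2})|m||n| .
\]
Write $\kappa=\kappa_0+\kappa_1X+O(X^2)$. Since $n$ is arbitrary,
\begin{equation}\label{eq:J}
c=Jm+O(\delta^{1/2})|m|,\qquad
J=\begin{pmatrix}1+\kappa_0&\kappa_1-\kappa_0\\
-\kappa_0&-\kappa_1-6(1+\kappa_0)\end{pmatrix}.
\end{equation}

\textbf{Step 3.} We check the bordering and compute the determinant.

If $m=0$, then $v=0$ on $[0,3/4)$ by Lemma~\ref{lem:concentration}, and $c=0$
by \eqref{eq:J}. Thus $\cT v=0$ on $[0,1]$. Since $p(X,X)\ne0$ for $0<X<1$,
uniqueness for Abel's equation gives $v=0$. So $(\mu_t,\iota)$ is a bordering,
and $E_t=J+O(\delta^{1/2})$.

Finally, $A=1-tX/2+O(X^2)$ and $B=t(1-36X)+O(X^2)$. Hence $\kappa_0=t$ and
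$\kappa_1=t^2/2-36t$, and
\[
\det J=-\kappa_1-\kappa_0^2-6(1+\kappa_0)^2=-\tfrac{15}2t^2+24t-6 .\qedhere
\]
\end{proof}

It remains to prepare the comparison of volumes. Since $T_t:\cX_0\to\cY_0$ is
invertible, there is a unique even distribution $\zeta_t$, invariant under
rotations about the axis, such that
\begin{equation}\label{eq:zeta}
\int_{\sph}\zeta_t\,T_t\phi=\int_{\sph}\rho_t^3\,\phi
\qquad\text{for all }\phi\in H^M .
\end{equation}
It is smooth by ellipticity, and it depends continuously on $t$ in
$(H^{M+1/2})^*$. Define
\[
Q_t(\phi)=\int_{\sph}\zeta_t(u)\int_0^{2\pi}
W\Bigl(\frac{g}{A+YB}\,\dot\phi^2-2\phi^2\Bigr)\,d\tau\,du .
\]

\begin{lemma}\label{lem:volume}
Let $\delta$ be small and $t\in[0,1]$. If the Fourier series of $\phi\in H^M$
in $\varphi$ contains only multiples of $4$ different from zero, then
\[
Q_t(\phi)\ge2\int_{\sph}\rho_t^3\phi^2 .
\]
\end{lemma}

\begin{proof}
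\textbf{Step 1.} We prove that $\zeta_t$ is nonnegative.

Put $\omega(S)=\zeta_t(u_S)(S+\delta(1-S))(1-S)^{-1/2}$. By \eqref{eq:mode0}
and \eqref{eq:zeta},
\begin{equation}\label{eq:omega}
\int_X^1\cK(S,X)\,\omega(S)\,dS=f(X):=\frac1{2hg^3},\qquad 0<X<1 .
\end{equation}
The function $f$ is bounded in $C^1$ and bounded away from zero. Letting
$X\to1$ shows that $\omega>0$ near $1$. Let $(X_0,1)\subset(0,1)$ be the
largest interval on which $\omega>0$. For $X\in[X_0,1)$ with $X>0$, the measure
$d\pi_X=\cK(S,X)\omega(S)\,dS/f(X)$ is a probability measure on $(X,1)$.

The kernel $\cK$ is comparable to the decreasing function
$\lambda(Y)=\delta Y^{-1/2}(Y+\delta)^{-3/2}$. So \eqref{eq:omega} gives
\begin{equation}\label{eq:mass}
\int_X^{X+y}\omega\le\frac C{\lambda(y)},\qquad X_0\le X<X+y\le1 .
\end{equation}
Summing over intervals of length at most $\delta$, we get
$\int_{X_0}^1\omega\le C$. Consequently
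\begin{equation}\label{eq:tail}
\pi_X\{Y>\delta^{1/4}\}\le C\lambda(\delta^{1/4})\le C\delta^{1/2}.
\end{equation}

Suppose that $X_0>0$, so that $\omega(X_0)=0$. Differentiate \eqref{eq:omega}
at $X_0$. To do so near the diagonal, use $Y$ as the variable of integration
and then integrate by parts. The boundary term vanishes because
$\omega(X_0)=0$. We obtain
\[
\frac{f'(X_0)}{f(X_0)}=\int\partial_X\log\cK\,d\pi_{X_0}
\ge\int\frac{d\pi_{X_0}}{2Y}-C\ge\frac{\delta^{-1/4}}4-C,
\]
by \eqref{eq:tail}. This is impossible for small $\delta$. Hence $X_0=0$.

\textbf{Step 2.} We show that
\begin{equation}\label{eq:mean}
\int(1-S)\,d\pi_X\ge\tfrac12(1-X)^2,\qquad 0<X<1 .
\end{equation}

Let $\xi=1-X$ and $0<y\le\xi/2$. By \eqref{eq:mass}, and since
$y^{1/2}\lambda(y)$ decreases,
\[
\pi_X\{1-S\le y\}\le C\lambda(\xi/2)/\lambda(y)\le C(y/\xi)^{1/2}.
\]
So there is a constant $\xi_0>0$ such that $1-S>\xi_0\xi$ with probability at
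least $1/2$. This proves \eqref{eq:mean} for $\xi\le\xi_0$. For $\xi>\xi_0$,
\eqref{eq:tail} shows that the integral is at least
$(\xi-\delta^{1/4})(1-C\delta^{1/2})\ge\xi/2$.

\textbf{Step 3.} We apply Wirtinger's inequality on the parallels.

Along the great circle,
\[
\dot\phi=\dot\varphi\,\partial_\varphi\phi+\dot e_3\,\partial_{x_3}\phi,
\qquad \dot\varphi^2=\frac{1-S}{(1-X)^2}.
\]
Average $\dot\phi^2$ over the rotations about the axis and over the two
parameters $\pm\tau$. The mixed term cancels, since $\dot e_3$ is odd in $\tau$
while $\dot\varphi$ and $e_3$ are even. On each parallel, the mean of
$(\partial_\varphi\phi)^2$ is at least $16$ times the mean of $\phi^2$. Also
$g\ge1$ and $A+YB\le2$. Since $\zeta_t\ge0$, we conclude from
\eqref{eq:omega} that
\[
Q_t(\phi)\ge\int_{\sph}\rho_t^3\phi^2
\Bigl(8\int\frac{1-S}{(1-X)^2}\,d\pi_X-2\Bigr),\qquad X=x_3^2 .
\]
By \eqref{eq:mean}, the bracket is at least $2$.
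\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1.} We choose $\delta$ and a critical value of $t$.

By Lemma~\ref{lem:analytic}, the operator $T_t:H^M\to H^{M+1/2}$ depends
analytically on $(t,\delta)$. For $t=0$ and $\delta=1$ it is the Funk
transform, which is invertible. So $T_0$ is invertible for all $\delta$ outside
a discrete subset of $(0,1]$. Fix such a $\delta$, small enough for
Proposition~\ref{prop:det} and Lemma~\ref{lem:volume}. Then $T_t$ is invertible
for all but finitely many $t\in[0,1]$. The continuous function $\det E_t$
therefore has finitely many zeros, and it changes sign at some $t_*\in(0,1)$.

\textbf{Step 2.} We solve the nonlinear equation in a suitable symmetry class.

Since $T_{t_*}$ is Fredholm, it fails to be invertible on $\cX_k$ for only
finitely many $k$, and $k=0$ is not among them. For each such $k$, choose a
bordering valid near $t_*$. For $k=4$, take that of
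Proposition~\ref{prop:det}. Let $d_k(t)$ be the determinant of its effective
matrix, which is nonzero for $t\ne t_*$ near $t_*$. Now let $k$ be the largest
multiple of $4$ for which $d_k$ changes sign at $t_*$.

Let $\cX$ and $\cY$ be the closed spans of the spaces $\cX_{jk}$ and
$\cY_{jk}$, $j\ge0$. They consist of the even functions that are invariant
under $\varphi\mapsto-\varphi$ and $\varphi\mapsto\varphi+2\pi/k$. Hence
$\mathcal F(t,\cdot)$ maps a neighborhood of $0$ in $\cX$ to $\cY$. The direct
sum of the chosen borderings for the multiples of $k$ is a bordering
$(\tilde\mu_t,\tilde\iota)$ of $T_t:\cX\to\cY$. Its determinant is the product
of the corresponding $d_{jk}(t)$. By the choice of $k$, this product changes
sign at $t_*$.

By the implicit function theorem, the system
\[
\mathcal F(t,\phi)=\tilde\iota c,\qquad\tilde\mu_t\phi=m
\]
has a unique small solution $(\phi(t,m),c(t,m))$ for $(t,m)$ near $(t_*,0)$.
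We have $c(t,0)=0$, and $D_mc(t,0)$ is the effective matrix. Take
$t_-<t_*<t_+$ close to $t_*$. On every sufficiently small ball about $0$, the
maps $c(t_-,\cdot)$ and $c(t_+,\cdot)$ have Brouwer degrees of opposite signs.
By homotopy invariance, $c(t,m)=0$ for some $t\in[t_-,t_+]$ and some $m$ on the
boundary of the ball. We thus find
\[
t_j\to t_*,\qquad 0\ne\phi_j\to0\ \text{ in }\cX,\qquad
\mathcal F(t_j,\phi_j)=0 .
\]

\textbf{Step 3.} We compare the two bodies.

Let $L_j$ and $K_j$ have the radial functions $\rho_{t_j}$ and
$\rho_{t_j}(1+\phi_j)$. They are origin-symmetric, and their central sections
have equal $q_\delta$-perimeters. Since $\phi_j\to0$ in $C^2$, the body $K_j$
is convex with positive curvature for large $j$. Its perimeter function is that
of $L_j$, which is real-analytic. The derivative of $P_{q_\delta}$ at $K_j$ is
Fredholm, since this condition is open. By Lemma~\ref{lem:analytic}, the
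boundary of $K_j$ is real-analytic.

Put $\varepsilon_j=\|\phi_j\|_{H^M}$. Then $T_{t_*}(\phi_j/\varepsilon_j)\to0$.
Since $T_{t_*}$ is Fredholm, a subsequence of $\phi_j/\varepsilon_j$ converges
in $\cX$ to a nonzero $\phi_*\in\ker T_{t_*}$. The component of $\phi_*$ in
$\cX_0$ vanishes. So Lemma~\ref{lem:volume} applies to $\phi_*$, and $K_j$ is
not invariant under all rotations about the axis.

Polar coordinates and \eqref{eq:zeta} give
\[
|K_j|-|L_j|=\int_{\sph}\rho_{t_j}^3(\phi_j+\phi_j^2)+O(\varepsilon_j^3)
=\int_{\sph}\zeta_{t_j}\,T_{t_j}(\phi_j+\phi_j^2)+O(\varepsilon_j^3).
\]
Substitute for $T_{t_j}\phi_j$ from \eqref{eq:taylor}, using
$\mathcal F(t_j,\phi_j)=0$. This yields
\[
|K_j|-|L_j|=-\tfrac12Q_{t_j}(\phi_j)+O(\varepsilon_j^3)
=-\tfrac12\varepsilon_j^2\bigl(Q_{t_*}(\phi_*)+o(1)\bigr).
\]
By Lemma~\ref{lem:volume}, $Q_{t_*}(\phi_*)>0$. Hence $|K_j|<|L_j|$ for large
$j$ in the subsequence. The images of $K_j$ and $L_j$ under
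$\operatorname{diag}(1,1,\delta^{-1/2})$ are the required bodies $K$ and $L$,
with $t=t_j$.
\end{proof}

\end{document}
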